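\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf MSE Lower Bounds for Proximal Denoising\\ with Arbitrary Semidefinite Regularizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The worst case normalized MSE of a proximal denoiser at a signal $x_0$ is the mean-squared-distance of a Gaussian vector to the scaled subdifferential of the regularizer. The same geometry fixes the number of Gaussian measurements needed to recover $x_0$. For low-rank tensors, and for matrices that are both sparse and low rank, every known tractable regularizer makes these quantities much larger than the degrees of freedom. We prove that semidefinite programming cannot close this gap. Suppose the regularizer is described by an $N\times N$ linear matrix inequality, with arbitrary coefficients and auxiliary variables. Then, for most signals, both quantities are bounded below by the detection threshold of polynomials of degree about $\log N$. Up to powers of $\log(Nd)$, the bound is $d^{p/2}$ for rank-one tensors of order $p$ and side $d$, and $\min\{k^2,d\}$ for $k$-sparse rank-one $d\times d$ matrices. No complexity assumption is used. The proof rests on a positivity theorem: a matrix-valued function that is nonnegative against squares of low degree becomes positive semidefinite after a small amount of noise, up to an exponentially small error. This theorem also shows that a semidefinite relaxation of Max-3XOR needs size $\exp(\Omega(n/\log^2n))$ to beat the trivial approximation ratio, even on random instances.
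\end{abstract}

\section{Introduction}

Suppose a structured signal $x_0\in\R^n$ is observed as $y=x_0+\sigma g$, where $g$ is standard normal. A convex regularizer $f:\R^n\to\R$ and a parameter $\lambda\ge0$ give the estimate
\[
\prox_f(y,\sigma\lambda)=\arg\min_x\ \tfrac12\|y-x\|_2^2+\sigma\lambda f(x).
\]
Oymak and Hassibi \cite[Theorem 1.1]{OH} found the worst case of its normalized mean-squared-error (NMSE):
\begin{equation}\label{OH}
\sup_{\sigma>0}\frac{\E\|\prox_f(x_0+\sigma g,\sigma\lambda)-x_0\|_2^2}{\sigma^2}=\D(\lambda\partial f(x_0)),\qquad \D(\Cc):=\E[\operatorname{dist}(g,\Cc)^2].
\end{equation}
This formula evaluates a given regularizer. It leaves open how small the error can be made by choosing the regularizer well.

For sparse vectors and low-rank matrices, the $\ell_1$ and nuclear norms bring \eqref{OH} within a logarithmic factor of the degrees of freedom. For other basic structures, no comparable regularizer has been found. A $d\times d$ matrix $vv^T$ with $k$-sparse $v$ has $k$ degrees of freedom, but combining the $\ell_1$ and nuclear norms does not improve on $\min\{k^2,d\}$ \cite{OJFEH}. A tensor $v^{\otimes p}$ has $d$ degrees of freedom, but the known tractable regularizers need at least about $d^{p/2}$ \cite{MHWG,BM}. Regularizers of the right order exist \cite{CRPW,ROV}, but their known descriptions have exponential size.

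Has a better tractable regularizer been overlooked? We show that it has not, if tractable means representable by a semidefinite program (SDP) of moderate size. Three definitions are needed.

\begin{itemize}
\item \emph{Size:} A set $\Cc\subset\R^n$ has size $N$ if $\Cc=\{x:\ A(x,u)\succeq0\text{ for some }u\}$, where $A$ is an affine map into the symmetric $N\times N$ matrices. The coefficients of $A$ and the dimension of $u$ are unrestricted. A function has size $N$ if its epigraph does.
\item \emph{Statistical dimension:} Let $T_f(x_0)$ be the closed cone generated by $\{z:f(x_0+z)\le f(x_0)\}$, and let $T_f(x_0)^*$ be its polar. Put $\delta_f(x_0)=\D(T_f(x_0)^*)$. Since $\lambda\partial f(x_0)\subset T_f(x_0)^*$, we have $\D(\lambda\partial f(x_0))\ge\delta_f(x_0)$ for every $\lambda\geq 0$.
\item \emph{Low-degree threshold:} Let $\mu$ be a finitely supported distribution on the unit sphere, and let $x,x'$ be independent samples from it. For $K\ge1$, put
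\begin{equation}\label{Z}
Z_K(t)=\sum_{j=0}^K\frac{t^{2j}}{j!}\,\E|\ip{x}{x'}|^j,
\end{equation}
and let $t_K(\mu)$ be the positive solution of $Z_K(t)=2$.
\end{itemize}

Without the absolute values, $Z_K(t)$ is the squared norm of the degree-$K$ likelihood ratio for testing $g$ against $tx+g$ \cite{KWB}. Thus polynomials of degree $K$ cannot separate the two hypotheses when the signal strength is below $t_K(\mu)$.

\begin{thm}[Worst case NMSE of any semidefinite regularizer]\label{main}
There is an absolute constant $c_1$ with the following property. Let $\mu$ be a finitely supported distribution on the unit sphere of $\R^n$, let $f:\R^n\to\R$ be a convex function of size $N$, and let $0<\beta<1$. Put $L=\log(16Nn/\beta)$ and $K=\lceil c_1L\log^2L\rceil$. Then, with probability at least $1-\beta$ over $x_0\sim\mu$,
\begin{equation}\label{mainbound}
\inf_{\lambda\ge0}\ \sup_{\sigma>0}\frac{\E\|\prox_f(x_0+\sigma g,\sigma\lambda)-x_0\|_2^2}{\sigma^2}\ \ge\ \delta_f(x_0)\ \ge\ \frac{t_K(\mu)^2}{32}-4\log\frac e\beta .
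\end{equation}
\end{thm}

\noindent{\bf Remark 1:} The regularizer may be designed with full knowledge of $\mu$ and with unlimited computation. It need not be a norm or have any symmetry. The parameter $\lambda$ may depend on $x_0$.

\smallskip
\noindent{\bf Remark 2:} The bound on $\delta_f(x_0)$ also holds when $f$ takes the value $+\infty$ outside the support of $\mu$. Constraints can therefore be included in $f$.

\subsection{Examples}\label{examples}
In this subsection $L=\log(16Nd)$ and $\ell=L\log^2L$. Each bound holds for every $f$ of size $N$, for all but a $1/d$ fraction of the signals. Table \ref{tab} compares the bounds with what known regularizers achieve.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
 & $v^{\otimes p}$ & $vv^T$, $v$ is $k$-sparse\\ \hline
Known, exponential size & $d$ & $k\log(ed/k)$\\ \hline
Known, polynomial size & $d^{p/2}$ ($p$ even) & $\min\{d,\ k^2\log(ed/k)\}$\\ \hline
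Lower bound, any $f$ of size $N$ & $d^{p/2}/\ell^{\,p/2-1}$ & $\min\{d,\ k^2/\ell\}$\\ \hline
\end{tabular}
\caption{Order of $\delta_f(x_0)$. The first row uses the convex hull of the signals. The second uses the nuclear norm of a square flattening, or the $\ell_1$ norm \cite{CRPW,MHWG}. The last row is \eqref{extensor} and \eqref{exsparse}, without the additive term.}\label{tab}
\end{table}

\noindent\emph{1.} {\bf Rank-one tensors:} Let $p\ge3$ and $x_0=v^{\otimes p}$, with $v$ uniform on $\{\pm d^{-1/2}\}^d$. There is $c_p>0$ such that
\begin{equation}\label{extensor}
\delta_f(x_0)\ge c_p\,\frac{d^{p/2}}{\ell^{\,p/2-1}}-4\log(ed).
\end{equation}
For even $p$, no regularizer of quasi-polynomial size improves on flattening by more than a polylogarithmic factor. For every $p\geq3$, reaching $O(d)$ requires size $\exp(\Omega(d/\log^2d))$, while size $\exp(O(d))$ suffices.

\smallskip
\noindent\emph{2.} {\bf Simultaneously sparse and low-rank matrices:} Let $x_0=vv^T$, where $v\in\R^d$ is uniform among the vectors with exactly $k$ nonzero entries, each equal to $\pm k^{-1/2}$. There is an absolute $c>0$ such that
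\begin{equation}\label{exsparse}
\delta_f(x_0)\ge c\,\min\Big\{d,\ \frac{k^2}{\ell}\Big\}-4\log(ed).
\end{equation}
Up to polylogarithmic factors, no regularizer of quasi-polynomial size beats the better of the $\ell_1$ norm and the nuclear norm.

\subsection{Relevant literature}
The geometric theory of convex regularization was developed in \cite{CRPW,ALMT,OH}. Chandrasekaran and Jordan \cite{CJ} used it to trade computation against data along hierarchies of relaxations. Lower bounds for combinations of standard norms appear in \cite{OJFEH,MHWG}. Optimal regularizers with no restriction on size are studied in \cite{TGV,LOS}. There is also hardness conditional on the planted clique conjecture, for example \cite{BR}.

Unconditional bounds are known for the sum-of-squares (SoS) hierarchy. Barak et al.\ \cite{BHKKMP} introduced pseudo-calibration, which builds a candidate SDP solution from a truncated likelihood ratio. The difficult step is to show that the candidate is positive semidefinite. For tensor PCA and sparse PCA this was done by detailed combinatorial analysis \cite{HKPRSS,PR}. Hopkins et al.\ \cite{HKPRSS} also combined noise with low-degree projection to reduce SoS to spectra of low-degree matrix polynomials. Scalar low-degree bounds have been conjectured to imply SoS bounds in general \cite{HKPRSS,Hop}.

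For arbitrary SDPs, the closest work is that of Lee, Raghavendra and Steurer \cite{LRS}. They proved that approximating Max-3SAT beyond $7/8$ requires size $n^{\Omega(\log n/\log\log n)}$. Their argument places a hard instance on a small subset of the variables, so it does not apply to a Gaussian objective. For linear programs, Kothari, Meka and Raghavendra \cite{KMR} obtained size bounds $\exp(n^{c})$. Brown-Cohen and Raghavendra \cite{BCR} treated linear programs on random instances through pseudo-calibration.

We take the candidate solution from \cite{BHKKMP}. The idea of normalizing an arbitrary lift and testing it against a pseudo-density comes from \cite{LRS,BCR}. The new ingredient is Theorem \ref{pos}, which supplies the positivity. To the best of our knowledge, the following consequences are new.
\begin{itemize}
\item Superpolynomial lower bounds hold for \emph{arbitrary} SDP relaxations on \emph{random} inputs.
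\item In the Gaussian additive model, a bound on \eqref{Z} implies an SDP lower bound, and hence an SoS lower bound, for every signal distribution.
\item The size bound of \cite{LRS} for constraint satisfaction improves from quasi-polynomial to nearly exponential.
\end{itemize}

\section{Common regularizers and their sizes}
The class in Theorem \ref{main} contains the regularizers in standard use.

\smallskip
\noindent$\bullet$ {\bf Basic norms:} The $\ell_1$, weighted $\ell_1$, $\ell_{1,2}$ and total variation regularizers have size $O(n)$. The nuclear norm on $d\times d$ matrices has size $O(d)$.

\smallskip
\noindent$\bullet$ {\bf Combinations:} Sums, maxima and infimal convolutions of norms have size at most the sum of the individual sizes, plus a constant. Composition with a linear map preserves size. This covers the low-rank plus sparse regularizer and sums of nuclear norms of tensor flattenings.

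\smallskip
\noindent$\bullet$ {\bf Hierarchies:} The degree-$r$ SoS relaxation of an atomic norm with polynomially parametrized atoms in $d$ variables has size $d^{O(r)}$, for fixed polynomial data.

\smallskip
\noindent$\bullet$ {\bf Exact hulls:} The convex hull of $M$ points has size $O(M+n)$.

\section{Main Contributions}
\subsection{Notation}
For a nonempty bounded set $\Cc$, write $h_\Cc(v)=\sup_{x\in\Cc}\ip vx$. Its Gaussian width is $\omega(\Cc)=\E h_\Cc(g)$. Logarithms are natural unless a base is shown.

The symbol $\Omega$ denotes either $\R^n$ with the standard Gaussian measure or $\{\pm1\}^n$ with the uniform measure. Functions on the cube are identified with multilinear polynomials. For $0<\rho\le1$, the noise operator on these two spaces is, respectively,
\[
U_\rho G(x)=\E\,G(\rho x+\sqrt{1-\rho^2}\,g),\qquad\quad U_\rho G(x)=\E\,G(x\circ\xi).
\]
Here $\circ$ is the entrywise product, and the $\xi_i$ are independent signs with mean $\rho$. The operator $U_\rho$ is self-adjoint, contracts every $L^p$, and satisfies $U_\rho U_{\rho'}=U_{\rho\rho'}$. It multiplies the degree-$j$ Hermite or Walsh component by $\rho^j$.

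A \emph{matrix function} is a measurable map from $\Omega$ to the real symmetric $N\times N$ matrices. We put $\|G\|_p=(\E\|G\|_F^p)^{1/p}$, and write $G_-\succeq0$ for the negative part of $G$. The operator $U_\rho$ acts entrywise and preserves the semidefinite order.

\subsection{Results on denoising}
Theorem \ref{main} follows from a statement about sets: a set of small size that contains many signals must be wide.

\begin{thm}[Width of a semidefinite relaxation]\label{width}
There is an absolute constant $c_2$ with the following property. Let $\mu$ be as in Theorem \ref{main}. Let $\Cc$ be a subset of the unit ball that has size $N$, with $\mu(\Cc)\ge\beta>0$. For $t>0$, $0<\eta\le1$ and an integer $K\geq1$, put
\[
Z=4Z_K(t)/\beta^2,\qquad L=\log(4NZ/\eta).
\]
If $K\ge c_2\,\eta^{-3/2}L\log^2L$, then
\[
\omega(\Cc)\ge(1-\eta)\,t-\sqrt{2\log Z}-1 .
\]
\end{thm}

\noindent{\bf Remark:} Consider $\max_{\|v\|_2=1}\ip g{v^{\otimes p}}$, which is of order $\sqrt d$. Intersect any size-$N$ relaxation of this problem with the unit ball, and apply Theorem \ref{width} with \eqref{ttensor}. Its expected value is at least $c_p\,d^{p/4}/\ell^{\,p/4-1/2}-O(1)$, with $\ell$ as in Section \ref{examples}. The SoS hierarchy attains this tradeoff for random tensors up to logarithmic factors \cite{BGL,RRS}. In that sense it is optimal among all SDP relaxations.

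\subsection{Connecting to the linear inverse problem}
Let $\Phi$ be an $m\times n$ standard Gaussian matrix, and consider
\begin{equation}\label{cs}
\min_x f(x)\quad\text{subject to}\quad\Phi x=\Phi x_0 .
\end{equation}
This program has a phase transition at $m\approx\delta_f(x_0)$. Theorem \ref{main} and Fact \ref{almt} give the following.

\begin{cor}[Number of measurements]
Let $\Delta$ be the right side of \eqref{mainbound}, and let $m\le\Delta/2$. For a set of signals of $\mu$-measure at least $1-\beta$, the probability that $x_0$ is the unique solution of \eqref{cs} is at most $4e^{-c\Delta}$, where $c>0$ is absolute.
\end{cor}

\subsection{Positivity after noise}
\begin{defn}
A matrix function $W$ with $\|W\|_2<\infty$ is \emph{$J$-positive} if $\E\tr(WA^2)\ge0$ for every matrix function $A$ whose entries are polynomials of degree at most $J$.
\end{defn}

A $J$-positive function can have large negative eigenvalues. The next theorem says that a little noise almost removes them. The dimension $n$ does not appear, and the matrix size enters only through $\log N$.

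\begin{thm}[Positivity after noise]\label{pos}
There is an absolute constant $c_0$ with the following property. Let $0<\eta\le1$, $L\ge2+\log(N/\eta)$ and $J\ge c_0\,\eta^{-3/2}L\log^2L$. Then every $J$-positive $N\times N$ matrix function $W$ on $\Omega$ satisfies
\[
\E\tr\big(U_{e^{-\eta}}W\big)_-\le e^{-L}\,\|W\|_2 .
\]
\end{thm}

\subsection{Relation to constraint satisfaction}
A 3XOR instance is a list of equations $x_ix_jx_k=\pm1$ in a variable $x\in\{\pm1\}^n$. Write $x^{(3)}=(x_ix_jx_k)_{i<j<k}$. The fraction of satisfied equations is $(1+\ip I{x^{(3)}})/2$, for a vector $I$ with $\|I\|_1\le1$ that encodes the instance. A \emph{relaxation} is a convex set $\Cc$ containing every $x^{(3)}$. Its value on $I$ is $\sup_{z\in\Cc}(1+\ip Iz)/2$. In a random instance, the triples and signs are uniform and independent.

\begin{thm}[Random 3XOR]\label{xor}
For every $\epsilon>0$ there are an integer $\Delta$ and a constant $c>0$ such that the following holds for all large $n$. Let $\Cc$ be any relaxation of size at most $\exp(cn/\log^2n)$. With probability at least $1-\epsilon$, a random instance with $\Delta n$ equations has optimum at most $\frac12+\epsilon$, while the value of $\Cc$ is at least $1-\epsilon$.
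\end{thm}

Replacing each equation by four clauses gives the same size bound for approximating Max-3SAT beyond $7/8$. The exact hull has size $2^{O(n)}$, so the exponent is optimal up to the factor $\log^2n$.

\subsection{Organization of the paper}
\noindent$\bullet$ {\bf Section \ref{secpos}, Positivity:} We prove Theorem \ref{pos}. This is the core of the paper.

\smallskip
\noindent$\bullet$ {\bf Section \ref{secwidth}, Lower bounding the error:} We deduce Theorems \ref{width} and \ref{main}.

\smallskip
\noindent$\bullet$ {\bf Section \ref{secex}, Examples:} We bound the low-degree thresholds and obtain \eqref{extensor} and \eqref{exsparse}.

\smallskip
\noindent$\bullet$ {\bf Section \ref{secxor}, Constraint satisfaction:} We prove Theorem \ref{xor}.

\smallskip
\noindent The appendix states the cited facts and proves one approximation lemma.

\section{Positivity After Noise and Its Interpretation}\label{secpos}

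The negative part of a matrix function is detected by the projection $\Pi$ onto its negative eigenspace. Move a little noise onto $\Pi$, and call the result $F$. Then $0\preceq F\preceq I$, so
\begin{equation}\label{idea}
F=F^2+(F-F^2),\qquad 0\preceq F-F^2\preceq\tfrac14I .
\end{equation}
Because $F$ has been smoothed, $F^2$ is close to the square of a polynomial, and such squares cannot detect negativity. The remaining term is four times smaller than $\Pi$. Each small dose of noise therefore shrinks the negative part by a constant factor.

Iterating \eqref{idea} proves Theorem \ref{pos} with $J$ polynomial in $L$. To make $J$ nearly linear in $L$, we keep smoothing $F^2$ and remove its high-order terms in stages.

\subsection{Expanding a smoothed square}
Let $G$ be a matrix function that is the sum of a bounded function and a polynomial. For $0<\rho<1$ and $j\ge0$, define
\[
M_j^\rho[G]=(\rho^{-2}-1)^j\sum_{|\alpha|=j}\frac{(\partial^\alpha U_\rho G)^2}{\alpha!}\ \succeq\ 0,
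\]
where $\alpha$ runs over multi-indices.

\begin{lem}\label{expand}
We have
\begin{equation}\label{parseval}
\sum_{j\ge0}M_j^\rho[G]=U_\rho(G^2).
\end{equation}
If $G$ is bounded, $0<\rho'<\rho$ and $q=(1-\rho^2)/(1-\rho'^2)$, then
\begin{equation}\label{binom}
U_{\rho'/\rho}\,M_i^\rho[G]=\sum_{j\ge i}\binom jiq^i(1-q)^{j-i}M_j^{\rho'}[G].
\end{equation}
\end{lem}

\begin{proof}
Fix $x$. In the Gaussian case, expand $g\mapsto G(\rho x+\sqrt{1-\rho^2}\,g)$ in the orthonormal Hermite basis. Gaussian integration by parts shows that the coefficient with index $\alpha$ is
\[
(\rho^{-2}-1)^{|\alpha|/2}\,\partial^\alpha U_\rho G(x)/\sqrt{\alpha!}\,.
\]
On the cube, expand $G(x\circ\xi)$ in products of the orthonormal variables $x_i(\xi_i-\rho)/\sqrt{1-\rho^2}$. Since $U_\rho G(x)=G(\rho x)$ for multilinear $G$, the coefficients have the same form. In both cases Parseval's identity gives \eqref{parseval}.

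For \eqref{binom}, put $a=\rho'/\rho$ and apply \eqref{parseval} to the bounded function $\partial^\alpha U_\rho G$, where $|\alpha|=i$. Using $U_a\partial^\alpha=a^{-i}\partial^\alpha U_a$, we find
\[
U_a\big[(\partial^\alpha U_\rho G)^2\big]=a^{-2i}\sum_{\gamma\ge\alpha}\frac{(a^{-2}-1)^{|\gamma|-i}}{(\gamma-\alpha)!}\,(\partial^\gamma U_{\rho'}G)^2 .
\]
Multiply by $(\rho^{-2}-1)^i/\alpha!$ and sum over $\alpha$. For $|\gamma|=j$, Vandermonde's identity gives
\[
\sum_{\alpha\le\gamma,\ |\alpha|=i}\frac{\gamma!}{\alpha!\,(\gamma-\alpha)!}=\binom ji .
\]
It remains to note that $(\rho^{-2}-1)a^{-2}=q(\rho'^{-2}-1)$ and $a^{-2}-1=(1-q)(\rho'^{-2}-1)$. All terms are positive semidefinite, so the series may be rearranged.
\end{proof}

\subsection{Splitting a smoothed projection}
Fix $\eta$ and $L$ as in Theorem \ref{pos}. Let $R$ be the least integer with $2^R\ge4L$. For $0\le r\le R$, put
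\[
s_r=2^{r-R}\,\eta/2,\qquad\rho_r=\sqrt{1-s_r}=e^{-\tau_r},\qquad b_r=2^{r+2}r^2 .
\]
Since $s_r\le1/2$, we have $s_r/2\le\tau_r\le s_r$. Also $b_R\le32L\log_2^2(8L)$. Finally, put
\[
\epsilon_0=\tfrac14,\qquad\epsilon_r=\exp(-2^{r+1})\quad(r\ge1).
\]

\begin{lem}\label{split}
Let $\Pi$ be a matrix function whose values are orthogonal projections. There are matrix functions $S_r,V_r$, for $0\le r\le R$, such that
\[
U_{\rho_0}\Pi=S_0+V_0,\qquad U_{\rho_r/\rho_{r-1}}S_{r-1}=S_r+V_r\quad(r\ge1),
\]
and
\[
0\preceq V_r\preceq\epsilon_rI,\qquad S_r=\sum_{j\le b_r}p_{r,j}\,M_j^{\rho_r}[\Pi]\quad\text{with constants }p_{r,j}\in[0,1].
\]
\end{lem}

\begin{proof}
Because $\Pi^2=\Pi$, identity \eqref{parseval} gives
\begin{equation}\label{mass}
\sum_jM_j^\rho[\Pi]=U_\rho\Pi\preceq I .
\end{equation}
Put $F=U_{\rho_0}\Pi$, $S_0=F^2=M_0^{\rho_0}[\Pi]$ and $V_0=F-F^2$. The case $r=0$ is then \eqref{idea}.

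Let $r\ge1$. Since $s_{r-1}/s_r=1/2$, identity \eqref{binom} yields
\[
U_{\rho_r/\rho_{r-1}}S_{r-1}=\sum_{j\ge0}p_{r,j}M_j^{\rho_r}[\Pi],\qquad p_{r,j}:=\sum_{i\le b_{r-1}}p_{r-1,i}\binom ji2^{-j}.
\]
In particular, $0\le p_{r,j}\le\mathbb P(\mathrm{Bin}(j,\frac12)\le b_{r-1})$. Let $S_r$ consist of the terms with $j\le b_r$, and let $V_r$ be the rest.

We have $b_r/2-b_{r-1}=2^{r+1}(2r-1)\ge2^{r+1}r$. For $j>b_r$, Hoeffding's inequality therefore gives
\[
p_{r,j}\le\mathbb P\big(\mathrm{Bin}(b_r,\tfrac12)\le b_{r-1}\big)\le\exp\Big(-\frac{2(2^{r+1}r)^2}{b_r}\Big)=\epsilon_r .
\]
By \eqref{mass}, $V_r\preceq\epsilon_rI$.
\end{proof}

\subsection{The last piece is nearly a sum of squares}
The function $S_R$ contains derivatives of order at most $b_R$, and it has been smoothed for a time of order $\eta$. This is enough to approximate it very accurately.

\begin{lem}\label{last}
If $c_0$ is large enough, then every $J$-positive $W'$ satisfies
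\[
\E\tr(W'S_R)\ge-\tfrac14e^{-L}\|W'\|_2 .
\]
\end{lem}

\begin{proof}
Put $\varrho=\sqrt{\rho_R}$ and $G=U_\varrho\Pi$. For $|\alpha|\le b_R$, define the linear operator
\[
\Gamma_\alpha H=\Big(\frac{p_{R,|\alpha|}\,(\rho_R^{-2}-1)^{|\alpha|}}{\alpha!}\Big)^{1/2}\partial^\alpha U_\varrho H .
\]
Then $S_R=\sum_\alpha(\Gamma_\alpha G)^2$. Since $\rho_R^{-2}-1=(\varrho^{-2}-1)(\varrho^{-2}+1)\le3(\varrho^{-2}-1)$, identity \eqref{parseval} implies
\begin{equation}\label{dom}
\sum_\alpha\|\Gamma_\alpha H\|_F^2\le3^{b_R}\,U_\varrho\big(\|H\|_F^2\big)
\end{equation}
pointwise, whenever $H$ is the sum of a bounded function and a polynomial.

The entries of $\Pi$ are bounded by $1$, and $\varrho=e^{-\tau_R/2}$ with $\eta/8\le\tau_R/2\le1$. Apply Lemma \ref{approx} to each entry. This gives a symmetric matrix polynomial $A$ of degree at most $J$ such that $H=A-G$ satisfies
\[
\|H\|_4\le46\,N\eta^{-3/2}\exp\big(-\lfloor J\rfloor\,\eta^{3/2}/46\big).
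\]
Recall that $N\eta^{-3/2}\le e^{3L/2}$ and $b_R\le32L\log_2^2(8L)$. Hence, for $c_0$ large enough,
\[
\chi:=3^{b_R/2}\|H\|_4\le e^{-3L}.
\]

Each $\Gamma_\alpha A$ has degree at most $J$. So $S=\sum_\alpha(\Gamma_\alpha A)^2$ satisfies $\E\tr(W'S)\ge0$. Put $Y=\sum_\alpha\|\Gamma_\alpha H\|_F^2$. By \eqref{dom}, $\|Y\|_2\le\chi^2$. By \eqref{mass}, $\sum_\alpha\|\Gamma_\alpha G\|_F^2=\tr S_R\le N$. Expanding the squares and using the Cauchy--Schwarz inequality, we obtain the pointwise bound
\[
\|S-S_R\|_F\le2\sqrt{NY}+Y .
\]
Thus $\|S-S_R\|_2\le2\sqrt N\chi+\chi^2\le\frac14e^{-L}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{pos}}
Put $W_\tau=U_{e^{-\tau}}W$ and $m(\tau)=\E\tr(W_\tau)_-$. We make two observations.
\begin{itemize}
\item Every $W_\tau$ is $J$-positive. Indeed, $\E\tr(W_\tau A^2)=\E\tr\big(W\,U_{e^{-\tau}}(A^2)\big)$. By the definition of the noise operator, $U_{e^{-\tau}}(A^2)$ is an average of squares of polynomials of degree at most $J$.
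\item If $0\preceq V\preceq\epsilon I$, then $-\E\tr(W_\tau V)\le\epsilon\,m(\tau)$.
\end{itemize}

Fix $\tau\ge\tau_R$, and let $\Pi$ project onto the negative eigenspace of $W_\tau$ at each point. Using self-adjointness, move the noise from $W_\tau$ onto $\Pi$ one stage at a time. Lemma \ref{split} gives
\[
m(\tau)=-\E\tr(W_\tau\Pi)=-\sum_{r=0}^R\E\tr(W_{\tau-\tau_r}V_r)-\E\tr(W_{\tau-\tau_R}S_R).
\]
The two observations and Lemma \ref{last} now yield
\begin{equation}\label{renew}
m(\tau)\le\sum_{r=0}^R\epsilon_r\,m(\tau-\tau_r)+\tfrac14e^{-L}\|W\|_2\qquad(\tau\ge\tau_R).
\end{equation}

Put $\kappa=2^R/\eta$. Then $\kappa\tau_r\le2^{r-1}$, so
\begin{equation}\label{half}
\sum_{r=0}^R\epsilon_re^{\kappa\tau_r}\le\frac{e^{1/2}}4+\sum_{r\ge1}e^{-3\cdot2^{r-1}}<\frac12 .
\end{equation}
We claim that, for all $\tau\ge0$,
\begin{equation}\label{decay}
m(\tau)\le\Big(\sqrt N\,e^{-\kappa(\tau-\tau_R)}+\tfrac12e^{-L}\Big)\|W\|_2 .
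\end{equation}
For $\tau\le\tau_R$, this follows from $m(\tau)\le\sqrt N\|W\|_2$. For larger $\tau$, every argument on the right side of \eqref{renew} is at most $\tau-\tau_0$. Thus \eqref{renew} and \eqref{half} prove \eqref{decay} by induction on $\lceil\tau/\tau_0\rceil$.

Take $\tau=\eta$. Since $\tau_R\le\eta/2$, we have $\kappa(\eta-\tau_R)\ge2^{R-1}\ge2L$. Finally, $\sqrt Ne^{-2L}\le\frac12e^{-L}$. \qed

\section{Lower Bounding the Error}\label{secwidth}

\subsection{Normalizing the semidefinite description}
The coefficients of the description of $\Cc$ may be badly scaled. The following lemma removes this difficulty.

\begin{lem}\label{lift}
Let $\Cc$ be a bounded set of size $N$, and let $\pi$ be a finitely supported distribution on $\Cc$. There are matrices $Q_x\succeq0$, indexed by the support of $\pi$ and of a common order $N'\le N+1$, with $\E_\pi Q_x=I$ and the following property. If real numbers $c_x$ satisfy $\sum_xc_xQ_x\succeq0$, then
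\[
\sum_xc_x\ge0\qquad\text{and}\qquad\Big\langle v,\sum_xc_xx\Big\rangle\le\Big(\sum_xc_x\Big)h_\Cc(v)\quad\text{for all }v .
\]
\end{lem}

\begin{proof}
For each $x$ in the support, choose $u_x$ with $A(x,u_x)\succeq0$. Put $P_x=1\oplus A(x,u_x)$ and $\bar P=\E_\pi P_x$. Every $P_x$ vanishes on $\ker\bar P$. Choose a matrix $\Xi$ whose columns form a basis of the range of $\bar P$, with $\Xi^T\bar P\,\Xi=I$. Let $Q_x=\Xi^TP_x\Xi$.

Suppose that $\sum c_xQ_x\succeq0$. The matrix $\sum c_xP_x$ vanishes on $\ker\bar P$, so it too is positive semidefinite. Its first diagonal entry is $c=\sum c_x$, and hence $c\ge0$. If $c>0$, the fact that $A$ is affine gives
\[
A\Big(\frac1c\sum c_xx,\ \frac1c\sum c_xu_x\Big)=\frac1c\sum c_xA(x,u_x)\succeq0 .
\]
Thus $c^{-1}\sum c_xx\in\Cc$, which proves the inequality. If $c=0$, apply this argument to $c_x+\theta\pi(x)$ and let $\theta\downarrow0$.
\end{proof}

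\subsection{Proof of Theorem \ref{width}}
\noindent{\bf The candidate solution.} Apply Lemma \ref{lift} with $\pi=\mu(\,\cdot\mid\Cc)$, and put $\bar x=\E_\pi x$. Let $\nu$ be $\pi$ conditioned on $\tr Q_x\le2N'$. By Markov's inequality, $\nu\le(2/\beta)\mu$. On the support of $\nu$ we have $\|Q_x\|_F\le4N$.

For a unit vector $x$, define the truncated likelihood ratio
\[
\Lambda_t(g,x)=\sum_{j=0}^K\frac{t^j}{j!}\,\mathrm{He}_j(\ip gx),
\]
where $\mathrm{He}_j$ is the monic Hermite polynomial. It is the projection of $e^{t\ip gx-t^2/2}$ onto the polynomials of degree at most $K$. Therefore $U_\rho\Lambda_t=\Lambda_{\rho t}$, and
\begin{align}
\E[\Lambda_t(g,x)P(g)]&=\E P(g+tx)\qquad\text{if }\deg P\le K,\label{repro}\\
\E[\Lambda_t(g,x)\Lambda_t(g,x')]&=\sum_{j=0}^K\frac{t^{2j}}{j!}\ip x{x'}^j .\label{kernel}
\end{align}

Put $W(g)=\E_{x\sim\nu}[\Lambda_t(g,x)Q_x]$. If $A$ has degree at most $\lfloor K/2\rfloor$, then \eqref{repro} gives
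\[
\E\tr(WA^2)=\E_{x\sim\nu}\,\E\tr\big(Q_x\,A(g+tx)^2\big)\ge0 .
\]
So $W$ is $\lfloor K/2\rfloor$-positive. By \eqref{kernel} and $\nu\le(2/\beta)\mu$, we also have $\|W\|_2\le4N\sqrt Z$.

\smallskip
\noindent{\bf Making it feasible.} Put $s=e^{-\eta/2}t$, and let $\varepsilon(g)$ be the operator norm of $(U_{e^{-\eta/2}}W)_-$ at $g$. For $c_2$ large enough, Theorem \ref{pos} applies with $\eta/2$ and $4L$ in place of $\eta$ and $L$. It gives $\|\varepsilon\|_1\le e^{-4L}\|W\|_2$. Also $\|\varepsilon\|_2\le\|W\|_2$. By H\"older's inequality and $Z\ge4$,
\begin{equation}\label{theta}
\theta:=\|\varepsilon\|_{4/3}\le e^{-2L}\cdot4N\sqrt Z\le\eta/32 .
\end{equation}

Define
\[
a(g)=\E_{x\sim\nu}\,\Lambda_s(g,x),\qquad X(g)=\E_{x\sim\nu}[\Lambda_s(g,x)\,x].
\]
The coefficients $c_x=\nu(x)\Lambda_s(g,x)+\varepsilon(g)\pi(x)$ satisfy $\sum c_xQ_x=U_{e^{-\eta/2}}W+\varepsilon I\succeq0$. By Lemma \ref{lift},
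\begin{equation}\label{feas}
a+\varepsilon\ge0,\qquad\ip gX+\varepsilon\ip g{\bar x}\le(a+\varepsilon)\,h_\Cc(g).
\end{equation}

\smallskip
\noindent{\bf Its value.} From \eqref{repro} and \eqref{kernel},
\[
\E a=1,\qquad\E\ip gX=s,\qquad\E a^2\le Z .
\]
Write $\omega=\omega(\Cc)\ge0$ and $Y=h_\Cc(g)-\omega$. The functions $h_\Cc$ and $\ip\cdot{\bar x}$ are $1$-Lipschitz. By Fact \ref{conc}, $\|Y\|_4\le2$ and $\|\ip g{\bar x}\|_4\le2$. Take expectations in \eqref{feas}, and use $a_-\le\varepsilon$ and \eqref{theta}. This gives
\begin{equation}\label{value}
s\le(1+\theta)\,\omega+\E[a_+Y]+6\theta .
\end{equation}

We have $1\le\E a_+\le1+\theta$. Thus $b=a_+/\E a_+$ is a probability density with $\E b^2\le Z$. For $\gamma>0$, Jensen's inequality, the Cauchy--Schwarz inequality and Fact \ref{conc} give
\[
\gamma\,\E[bY]\le\log\E[be^{\gamma Y}]\le\tfrac12\log Z+\gamma^2 .
\]
Optimizing over $\gamma$ yields $\E[a_+Y]\le(1+\theta)\sqrt{2\log Z}$. Substitute this into \eqref{value}. Since $s/(1+\theta)\ge(1-\eta)t$ and $6\theta\le1$, the theorem follows. \qed

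\subsection{Proof of Theorem \ref{main}}
The first inequality in \eqref{mainbound} follows from \eqref{OH}. For the second, call a point $x_0$ in the support of $\mu$ \emph{exceptional} if $\mu\{x:f(x)\le f(x_0)\}<\beta$. All exceptional points lie in the sublevel set of the exceptional point with the largest value of $f$. Their total measure is therefore less than $\beta$.

Fix a point $x_0$ that is not exceptional, and let
\[
\Cc=\{x:\ f(x)\le f(x_0),\ \|x\|_2\le1\}.
\]
Then $\mu(\Cc)\ge\beta$. The unit ball has size $n+1$, by a Schur complement, so $\Cc$ has size $N+n+1$.

Apply Theorem \ref{width} with $\eta=1/2$ and $t=t_K(\mu)$, so that $Z=8/\beta^2$. The logarithm $L$ of that theorem is at most twice the $L$ of Theorem \ref{main}. Its hypothesis therefore holds for $c_1$ large enough, and
\[
\omega(\Cc)\ge\frac t2-\sqrt{2\log(8/\beta^2)}-1\ge\frac t2-4\sqrt{\log(e/\beta)} .
\]

On the other hand, every $x\in\Cc$ satisfies $x-x_0\in T_f(x_0)$ and $\|x-x_0\|_2\le2$. Hence $\ip g{x-x_0}\le2\operatorname{dist}(g,T_f(x_0)^*)$. Taking the supremum and then the expectation gives $\omega(\Cc)\le2\sqrt{\delta_f(x_0)}$. Therefore
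\[
\frac t4\le\sqrt{\delta_f(x_0)}+2\sqrt{\log(e/\beta)} .
\]
Squaring proves \eqref{mainbound}. The bound on $\delta_f(x_0)$ used finiteness of $f$ only on the support of $\mu$, which justifies Remark 2. \qed

\section{Calculation of the Low-Degree Thresholds}\label{secex}
Take $\beta=1/d$ in Theorem \ref{main}. Then $K$ is at most a constant multiple of $\ell$, where the constant depends only on $p$ in the tensor case. It remains to bound $t_K(\mu)$ from below. The calculations are standard; compare \cite{KWB,DKWB}.

\subsection{Rank-one tensors}
Here $\ip x{x'}=\ip v{v'}^p$. Khintchine's inequality gives $\E|\ip v{v'}|^{pj}\le(pj/d)^{pj/2}$. Since $j!\ge(j/e)^j$, the $j$th term of \eqref{Z} is at most
\[
\Big(\frac{e\,t^2\,p^{p/2}K^{p/2-1}}{d^{p/2}}\Big)^j\qquad(1\le j\le K).
\]
If the expression in parentheses equals $1/2$, then $Z_K(t)\le2$. Hence
\begin{equation}\label{ttensor}
t_K(\mu)^2\ge\frac{d^{p/2}}{2e\,p^{p/2}K^{p/2-1}},
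\end{equation}
which proves \eqref{extensor}.

\subsection{Sparse rank-one matrices}
Here $\ip x{x'}=\ip v{v'}^2$. Let $H$ be the size of the intersection of the supports of $v$ and $v'$. Given $H$, the variable $k\ip v{v'}$ is a sum of $H$ independent signs. Thus
\[
\E\ip v{v'}^{2j}\le k^{-2j}\,2^j\,j!\ \E H^j .
\]
The $i$th factorial moment of $H$ is at most $(k^2/d)^i$. The number of partitions of $j$ objects into $i$ blocks is at most $\binom jij^{\,j-i}$. Expanding $H^j$ in falling factorials therefore gives $\E H^j\le(k^2/d+j)^j$.

It follows that the $j$th term of \eqref{Z} is at most $\big(2t^2(1/d+K/k^2)\big)^j$. Hence
\[
t_K(\mu)^2\ge\frac1{4(1/d+K/k^2)}\ge\frac18\min\Big\{d,\frac{k^2}K\Big\},
\]
which proves \eqref{exsparse}.

\section{Proof of Theorem \ref{xor}}\label{secxor}
Take $\Delta=\lceil\epsilon^{-2}\rceil$. By Hoeffding's inequality and a union bound, the optimum is at most $\frac12+\epsilon$ with probability $1-o(1)$.

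Intersect $\Cc$ with the set of vectors whose entries lie in $[-1,1]$. This can only lower its value, and it adds at most $n^3$ to its size. Now $|h_\Cc(I)|\le1$ for every instance $I$. Fix a constant $0<\theta\le1/2$, to be chosen at the end.

\smallskip
\noindent{\bf The candidate solution.} Let $I$ be an instance that admits the functional $\pE$ of Fact \ref{grig}, of degree $2J$. Write $y^S=\prod_{i\in S}y_i$, and put
\[
\Lambda(y)=\sum_{|S|\le2J}\pE[y^S]\,y^S .
\]
For $y$ uniform on the cube, $\E[\Lambda(y)P(y)]=\pE[P]$ whenever $\deg P\le2J$. For $z\in\{\pm1\}^n$, let $I_z$ be the instance obtained by multiplying the sign of each equation by $z_iz_jz_k$. Then $\ip{I_z}{x^{(3)}}=\ip I{(z\circ x)^{(3)}}$.

Apply Lemma \ref{lift} to the law of $x^{(3)}$ for uniform $x$. This law has mean zero, and we index the resulting matrices by $x$. Let $\nu$ be the uniform distribution conditioned on $\tr Q_x\le N'/\theta$. Its density $\phi$ satisfies $\phi\le1/(1-\theta)\le2$ and $\|\phi-1\|_2^2\le2\theta$. Define
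\[
W(z)=\E_{x\sim\nu}[\Lambda(z\circ x)Q_x].
\]
If $A$ has degree at most $J$, the substitution $z=y\circ x$ gives
\[
\E\tr(WA^2)=\E_{x\sim\nu}\,\pE_y\big[\|Q_x^{1/2}A(y\circ x)\|_F^2\big]\ge0 .
\]
So $W$ is $J$-positive. Its Walsh coefficients are those of $\phi Q$, multiplied by numbers of modulus at most $1$. Hence $\|W\|_2\le2N'/\theta$.

\smallskip
\noindent{\bf Making it feasible.} Put $\rho=e^{-\theta}$ and $L=2+\log(2N'/\theta^2)$. If the constant $c$ in the size bound is small enough, then $J\ge c_0\theta^{-3/2}L\log^2L$ for large $n$. By Theorem \ref{pos}, the operator norm $\varepsilon(z)$ of $(U_\rho W)_-$ satisfies $\E\varepsilon\le\theta$. Put
\[
a(z)=\E_{x\sim\nu}[(U_\rho\Lambda)(z\circ x)],\qquad X(z)=\E_{x\sim\nu}[(U_\rho\Lambda)(z\circ x)\,x^{(3)}].
\]
As in \eqref{feas}, Lemma \ref{lift} gives $\ip{I_z}{X(z)}\le(a(z)+\varepsilon(z))\,h_\Cc(I_z)$.

\smallskip
\noindent{\bf Its value.} The expectation of the left side over $z$ is $\rho^3\,\pE[\ip I{y^{(3)}}]=\rho^3\ge1-3\theta$. Parseval's identity gives $\|a-1\|_2\le\|\phi-1\|_2\le\sqrt{2\theta}$. Therefore
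\[
\E_z[1-h_\Cc(I_z)]\le4\theta+\sqrt{2\theta}.
\]
When $I$ is a random instance, $I_z$ has the same distribution as $I$. Fact \ref{grig} fails with probability $o(1)$, so
\[
\E[1-h_\Cc(I)]\le4\theta+\sqrt{2\theta}+o(1).
\]
Choose $\theta$ small in terms of $\epsilon$, and apply Markov's inequality. \qed

\section{Discussion of the results}
Formula \eqref{OH} reduces the worst case error of a convex denoiser to the geometry of its regularizer. Theorem \ref{main} bounds that geometry in terms of the size of the regularizer and the moments of $\ip x{x'}$. For tensors and simultaneously structured matrices, the gap observed for standard norms is thus shared by all semidefinite regularizers of moderate size.

The results concern programs in which the regularizer is fixed before the data are seen. They do not cover general algorithms. In particular, they do not cover hierarchies that multiply the constraints $\Phi x=\Phi x_0$ by further polynomials.

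\subsection{Future directions}
\begin{itemize}
\item \emph{Fixed noise level:} The supremum in \eqref{OH} is approached as $\sigma\to0$. We have not proved a corresponding lower bound at a prescribed $\sigma$.
\item \emph{The logarithmic factor:} The factor $\log^2L$ comes from the $r^2$ in the cutoffs $b_r$. Removing it would give size $2^{\Omega(n)}$ in Theorem \ref{xor}.
\item \emph{Matching regularizers:} For tensors, the width bound is tight up to logarithms at all sizes. We have not constructed regularizers that match the bounds on $\delta_f(x_0)$ at intermediate sizes.
\end{itemize}

\appendix
\section{Auxiliary results}

\begin{fact}[Gaussian concentration, \cite{Led}]\label{conc}
If $h:\R^n\to\R$ is $1$-Lipschitz and $Y=h(g)-\E h(g)$, then $\E e^{\gamma Y}\le e^{\gamma^2/2}$ for all real $\gamma$. Consequently, $\|Y\|_4\le2$.
\end{fact}

\begin{fact}[Failure below the statistical dimension, {\cite[Theorem 7.1]{ALMT}}]\label{almt}
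There is an absolute $c>0$ such that, if $m\le\delta_f(x_0)/2$, then $x_0$ is the unique solution of \eqref{cs} with probability at most $4e^{-c\,\delta_f(x_0)}$.
\end{fact}

\begin{fact}[Pseudo-solutions of random 3XOR, \cite{Gri,Sch}]\label{grig}
For every $\Delta$ there is $c_\Delta>0$ such that the following holds with $J=\lfloor c_\Delta n\rfloor$. With probability $1-o(1)$, a random instance $I$ with $\Delta n$ equations admits a linear functional $\pE$ on the functions of degree at most $2J$ on $\{\pm1\}^n$, with
\[
\pE[1]=1,\qquad\pE[P^2]\ge0\ \text{ if }\deg P\le J,\qquad\pE[\ip I{y^{(3)}}]=1 .
\]
By the Cauchy--Schwarz inequality, $|\pE[y^S]|\le1$ for $|S|\le2J$.
\end{fact}

For complex $z$, define $U_z$ on polynomials by multiplying the degree-$j$ component by $z^j$.

\begin{fact}[Complex hypercontractivity in $L^4$, \cite{Wei,Epp}]\label{lens}
Let $z=(1-\zeta)/(1+\zeta)$ with $|\arg\zeta|\le\pi/3$. Then $\|U_zG\|_4\le\|G\|_4$ for every complex polynomial $G$ on $\Omega$.
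\end{fact}

This case is easy to check. For one random sign $\xi$,
\[
\E|a+b\xi|^4=|a|^4+|b|^4+4|a|^2|b|^2+2\operatorname{Re}(\bar a^2b^2).
\]
Replacing $b$ by $zb$ does not increase this if $|1-z^2|\le2(1-|z|^2)$, which is the condition on $\zeta$. The cube follows one coordinate at a time, and the Gaussian case follows by the central limit theorem.

The next lemma uses a conformal map of this region, in the manner of Eskenazis and Ivanisvili \cite{EI}.

\begin{lem}[Polynomial approximation after noise]\label{approx}
Let $0<\tau\le1$, let $J\ge0$ be an integer, and let $G\in L^4(\Omega)$ be real-valued. There is a real polynomial $A$ of degree at most $J$, depending linearly on $G$, such that
\[
\|U_{e^{-\tau}}G-A\|_4\le2\tau^{-3/2}\exp(-J\tau^{3/2}/2)\,\|G\|_4 .
\]
\end{lem}

\begin{proof}
First let $G$ be a polynomial. For $|w|<1$, put
\[
\zeta(w)=\Big(\frac{1-w}{1+w}\Big)^{2/3},\qquad\varphi(w)=\frac{1-\zeta(w)}{1+\zeta(w)} .
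\]
Then $|\arg\zeta(w)|<\pi/3$, $\varphi(0)=0$, and $\varphi$ has real Taylor coefficients. Expand
\[
U_{\varphi(w)}G=\sum_{j\ge0}w^jG_j .
\]
Since $\varphi(w)^k=O(w^k)$, the coefficient $G_j$ is a real polynomial of degree at most $j$. Fact \ref{lens} and Cauchy's estimate give $\|G_j\|_4\le\|G\|_4$.

Put $a=\tanh(\tau/2)^{3/2}$ and $w_0=(1-a)/(1+a)$. Then $\varphi(w_0)=e^{-\tau}$, $w_0\le e^{-2a}$ and $2a\ge\tau^{3/2}/2$. For $A=\sum_{j\le J}w_0^jG_j$,
\[
\|U_{e^{-\tau}}G-A\|_4\le\frac{w_0^{J+1}}{1-w_0}\|G\|_4\le\frac{e^{-2aJ}}{2a}\|G\|_4 .
\]
This is the required bound. The map $G\mapsto A$ is bounded in $L^4$, and polynomials are dense there, so the result extends to all $G\in L^4$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALMT} D. Amelunxen, M. Lotz, M. McCoy, J. Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference}, 2014.
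\bibitem{BHKKMP} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.}, 2019.
\bibitem{BM} B. Barak, A. Moitra. Noisy tensor completion via the sum-of-squares hierarchy. \emph{COLT}, 2016.
\bibitem{BR} Q. Berthet, P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.
\bibitem{BGL} V. Bhattiprolu, V. Guruswami, E. Lee. Sum-of-squares certificates for maxima of random tensors on the sphere. \emph{APPROX/RANDOM}, 2017.
\bibitem{BCR} J. Brown-Cohen, P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. \emph{SODA}, 2020.
\bibitem{CJ} V. Chandrasekaran, M. Jordan. Computational and statistical tradeoffs via convex relaxation. \emph{PNAS}, 2013.
\bibitem{CRPW} V. Chandrasekaran, B. Recht, P. Parrilo, A. Willsky. The convex geometry of linear inverse problems. \emph{Found. Comput. Math.}, 2012.
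\bibitem{DKWB} Y. Ding, D. Kunisky, A. Wein, A. Bandeira. Subexponential-time algorithms for sparse PCA. \emph{Found. Comput. Math.}, 2024.
\bibitem{Epp} J. Epperson. The hypercontractive approach to exactly bounding an operator with complex Gaussian kernel. \emph{J. Funct. Anal.}, 1989.
\bibitem{EI} A. Eskenazis, P. Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probab. Theory Related Fields}, 2020.
\bibitem{Gri} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 2001.
\bibitem{Hop} S. Hopkins. \emph{Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University, 2018.
\bibitem{HKPRSS} S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer. The power of sum-of-squares for detecting hidden structures. \emph{FOCS}, 2017.
\bibitem{KMR} P. Kothari, R. Meka, P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.
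\bibitem{KWB} D. Kunisky, A. Wein, A. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.
\bibitem{Led} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. AMS, 2001.
\bibitem{LRS} J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem{LOS} O. Leong, E. O'Reilly, Y. S. Soh. Optimal regularization under uncertainty: distributional robustness and convexity constraints. arXiv:2510.03464.
\bibitem{MHWG} C. Mu, B. Huang, J. Wright, D. Goldfarb. Square deal: lower bounds and improved relaxations for tensor recovery. \emph{ICML}, 2014.
\bibitem{OH} S. Oymak, B. Hassibi. Sharp MSE bounds for proximal denoising. \emph{Found. Comput. Math.}, 2016; arXiv:1305.2714.
\bibitem{OJFEH} S. Oymak, A. Jalali, M. Fazel, Y. Eldar, B. Hassibi. Simultaneously structured models with application to sparse and low-rank matrices. \emph{IEEE Trans. Inform. Theory}, 2015.
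\bibitem{PR} A. Potechin, G. Rajendran. Machinery for proving sum-of-squares lower bounds on certification problems. arXiv:2011.04253.
\bibitem{RRS} P. Raghavendra, S. Rao, T. Schramm. Strongly refuting random CSPs below the spectral threshold. \emph{STOC}, 2017.
\bibitem{ROV} E. Richard, G. Obozinski, J.-P. Vert. Tight convex relaxations for sparse matrix factorization. \emph{NIPS}, 2014.
\bibitem{Sch} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.
\bibitem{TGV} Y. Traonmilin, R. Gribonval, S. Vaiter. A theory of optimal convex regularization for low-dimensional recovery. arXiv:2112.03540.
\bibitem{Wei} F. Weissler. Two-point inequalities, the Hermite semigroup, and the Gauss--Weierstrass semigroup. \emph{J. Funct. Anal.}, 1979.
\end{thebibliography}

\end{document}
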